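\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\sV}{\mathsf V}
\newcommand{\Rg}{R_{n,d}^{\mathrm{glob}}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\abs}[1]{\left|#1\right|}

\title{The Global Minimax Rate for Quantum Entropy Estimation\\
under Fixed Single-Copy Measurements}
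\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimax mean squared error for estimating the von Neumann
entropy of a \(d\)-dimensional state from \(n\) outcomes of a projective
3-design, such as the Haar or the global Clifford measurement. For all
\(d\ge C\) and all \(n\ge1\), it is of order
\[
 \log^2\left(1+\frac{d^{3/2}}{\sqrt n\,\log^2d}\right)
 +\frac dn\log^2\left(1+\frac nd\right).
\]
The lower bound holds for every fixed rank-one POVM\@. The second term is the
lower bound of Song (2026). The first term is new. It has order
\(d^3/(n\log^4d)\) once \(n\ge d^3/\log^4d\), and it dominates unless
\(n\ge\exp(cd/\log^2d)\). The rate is attained by applying an entire
approximation of \(-x\log x\) to an average of classical shadows with random
complex weights. The lower bound moves a Wishart prior along a curve that
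preserves order \(\log d\) moments. It also shows that adaptive single-copy
protocols need at least \(cd^3/\log^5d\) copies to estimate the entropy or the
spectrum to constant accuracy, which is optimal up to one factor of
\(\log d\).
\end{abstract}

\section{Introduction}

A quantum state on \(\C^d\) is described by a density matrix \(\rho\), and its
von Neumann entropy is
\[
 S(\rho)=-\tr(\rho\log\rho).
\]
We study the estimation of \(S(\rho)\) when \(n\) copies of the state are
measured one at a time. In the main model the same measurement \(\nu\) is
applied to every copy, as in classical-shadow protocols \citep{HKP2020}. Let
\(\Rg(\nu)\) be the minimax mean squared error over all states.

\citet{Song2026a} proved that every fixed rank-one POVM satisfies
\begin{equation}
 \Rg(\nu)\ge c\,\frac dn\log^2\left(\frac n{4d}\right),
 \qquad d\ge C,\quad n\ge Cd,
\label{eq:song}
\end{equation}
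with universal constants, and left a matching upper bound open. That paper
also found the local minimax rate near \(I/d\), and an extension of the local
result to larger radii is reported by \citet{Senge2026}. For measurements of
bounded frame spread, \citet{Song2026b} showed that fixed accuracy requires
order \(d^2\) observations. The same paper notes that tomography gives bounded
risk from \(O(d^3\log^3d)\) observations, and leaves the range between the two
unresolved.

More is known in neighboring experiments. For a discrete distribution, the
minimax rate follows from polynomial approximation and moment matching
\citep{Jiao2015,WuYang2016}, a method that goes back to \citet{Lepski1999} and
\citet{CaiLow2011}. With collective quantum measurements, constant accuracy
takes order \(d^2/\log^4d\) copies. The lower bound is due to
\citet{Wang2026}, a bound \(d^{2-\gamma}\) was obtained concurrently by
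\citet{FOW2026}, and the upper bound is due to \citet{CGW2026}. With
single-copy measurements, \citet{PTTW2025} estimated the spectrum from
\(o(d^3)\) copies. \citet{BST2026} reduced this number to \(O(d^3/\log^4d)\)
at constant accuracy and conjectured that their bound is optimal even among
adaptive protocols. The single-copy lower bounds that we know of, for either
the entropy or the spectrum, are at most quadratic in \(d\).

Our main result identifies the global rate as
\begin{equation}
 \mathfrak r_{n,d}
 =\log^2\left(1+\frac{d^{3/2}}{\sqrt n\,\log^2d}\right)
 +\frac dn\log^2\left(1+\frac nd\right).
\label{eq:rate}
\end{equation}
For \(d\ge C\) and every \(n\), we prove \(\Rg(\nu)\gtrsim\mathfrak r_{n,d}\)
for every fixed rank-one POVM, and \(\Rg(\nu)\lesssim\mathfrak r_{n,d}\) for a
class of measurements that contains all projective 3-designs. When \(n\ge d^3\)
is polynomial in \(d\), the new lower bound exceeds \eqref{eq:song} by a factor
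of order \(d^2/\log^6d\), under the same assumptions. The lower bound has an
adaptive version, which proves the constant-accuracy case of the conjecture of
\citet{BST2026} up to one logarithmic factor.

The lower bound builds on the interpolation method that \citet{Liu2026}
developed for \(\tr(\rho^t)\) with \(t\) fixed. From that work come the use of
Gaussian rank-one perturbations with moving, moment-matched weights, a smooth
cutoff, and martingale bounds for products of score matrices with distinct
indices. Liu treats boundedly many perturbations and sample sizes below \(d\).
We need up to order \(d\) perturbations, order \(\log d\) matched moments, and
arbitrarily large \(n\). The new ingredients are an exact remainder formula
for the derivative of the mixture likelihood, a curve of weights that gives the
optimal entropy gap, and the removal of the directions that a fixed measurement
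observes too accurately.

The upper bound shares with \citet{PTTW2025} and \citet{BST2026} the idea of
estimating a smooth surrogate without bias. Their algorithms first learn a
projector that separates large from small eigenvalues. Our estimator has no
such step, because a single entire function approximates \(-x\log x\) on the
whole spectrum.

Section~\ref{sec:model} defines the experiments. Section~\ref{sec:upper}
presents the estimator, and Section~\ref{sec:lower} states the lower bounds and
their consequences. Section~\ref{sec:conclusion} lists what remains open. The
appendices contain the proofs.

\section{Observation model and risks}
\label{sec:model}

We write \(\norm\cdot\), \(\norm\cdot_F\) and \(\norm\cdot_1\) for the
operator, Frobenius and trace norms, and \(\Theta_d\) for the set of states.
The letters \(c,C\) denote positive constants that may change from line to
line. They are universal unless stated otherwise.

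A rank-one POVM is given by rank-one projectors \(P_z\) and a probability
measure \(\nu\) with \(\int P_z\,\nu(dz)=I/d\). In state \(\rho\), its outcome
\(Z\) has \(\nu\)-density \(d\tr(\rho P_z)\). Every POVM is a post-processing
of a rank-one POVM, so the restriction to rank one costs nothing in lower
bounds. For independent outcomes \(Z_1,\ldots,Z_n\), put
\[
 \Rg(\nu)=\inf_{\widehat S}\sup_{\rho\in\Theta_d}
 \E_\rho\{\widehat S-S(\rho)\}^2.
\]
The local risk \(R_{n,d}^{\mathrm{loc}}(r;\nu)\) restricts the supremum to
\(\norm{\rho-I/d}\le r\).

An \emph{adaptive protocol} chooses the rank-one POVM for each copy as a
measurable function of a random seed and the earlier outcomes. Let \(P_t\) be
the projector observed at step \(t\). Relative to its law under \(I/d\), the
whole record has density
\begin{equation}
 \prod_{t=1}^n d\tr(\rho P_t).
\label{eq:likelihood}
\end{equation}
We denote by \(R_{n,d}^{\mathrm{ad}}\) the global risk with the infimum taken
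over adaptive protocols as well as estimators. All these risks are
nonincreasing in \(n\).

An upper bound requires an assumption, since a general POVM need not identify
the entropy. Call \(\nu\) \emph{\(\kappa\)-regular} if there is a Hermitian
matrix \(X=X(Z)\), the shadow, such that
\begin{equation}
 \E_\rho X=\rho,\qquad \norm X\le\kappa d,\qquad
 \E_\rho\{\tr(OX)\}^2\le\kappa\norm O_F^2
\label{eq:regular}
\end{equation}
for all states \(\rho\) and all Hermitian \(O\).

Every projective 3-design is \(4\)-regular with \(X=(d+1)P_Z-I\). Indeed, for
traceless \(O\), the third-moment identity gives
\[
 \E_\rho\{\tr(OX)\}^2
 =\frac{d+1}{d+2}\{\tr(O^2)+2\tr(\rho O^2)\}\le3\norm O_F^2,
\]
as in \citet{HKP2020}. Since \(\tr X=1\), the variance of \(\tr(OX)\) is at
most \(3\norm O_F^2\) for every Hermitian \(O\), and its squared mean is at
most \(\norm O_F^2\). This covers the Haar measurement and, for \(d=2^q\), the
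global Clifford measurement \citep{Webb2016,Zhu2017}.

\section{A global upper bound}
\label{sec:upper}

The estimator has two components. The first is an approximation of
\(-x\log x\) at resolution \(h>0\). Let \(J(z)=(\sin\sqrt z/\sqrt z)^4\). This
function is entire, \(J(0)=1\), and \(0\le J(y)\le\min(1,y^{-2})\) for
\(y>0\). Define
\begin{equation}
 f_h(x)=-x\log x-\int_0^\infty\min(x,y)\,J(y/h)\,\frac{dy}y,
 \qquad x\ge0.
\label{eq:fh}
\end{equation}
Then \(f_h''(x)=\{J(x/h)-1\}/x\). Hence \(f_h\) extends to an entire function
and can be applied to any square matrix.

The second component removes the plug-in bias. Let \(\omega=2e^{i\vartheta}\),
where \(\vartheta\) has density \((1+\cos\vartheta)/(2\pi)\) on \([0,2\pi]\).
Then
\begin{equation}
 \E\omega=1,\qquad \E\omega^j=0\quad(j\ge2).
\label{eq:weights}
\end{equation}
Draw independent copies \(\omega_t\) of \(\omega\) and a Poisson variable \(N\)
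with mean \(n/2\), independently of each other and of the data. With
\(X_t=X(Z_t)\), set
\begin{equation}
 \widehat\rho=\frac2n\sum_{t=1}^N\omega_tX_t,
 \qquad T=\tr f_h(\widehat\rho),
 \qquad h=\frac K{\log^2d}\sqrt{\frac dn}.
\label{eq:estimator}
\end{equation}
If \(N\le n\), let \(\widehat S\) be the point of \([0,\log d]\) closest to
\(T\). Otherwise let \(\widehat S=0\). Averaging \(\widehat S\) over \(N\) and
the weights gives a nonrandomized estimator whose risk is no larger.

\begin{theorem}[Global upper bound]
\label{thm:upper}
For every \(\kappa\ge1\) there are constants \(K,C\), depending only on
\(\kappa\), such that, for all \(d\ge C\), all \(n\ge1\), and every
\(\kappa\)-regular measurement,
\[
 \sup_{\rho\in\Theta_d}\E_\rho\{\widehat S-S(\rho)\}^2\le C\,\mathfrak r_{n,d}.
\]
\end{theorem}

By \eqref{eq:weights} and Poisson sampling, \(T\) is exactly unbiased for
\(\tr f_h(\rho)\), which differs from \(S(\rho)\) by at most \(C\log(1+dh)\).
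The matrix \(\widehat\rho\) is not Hermitian, but it lies within order
\(\sqrt{d/n}\) of \(\rho\). At distance \(u\) from the positive axis, \(f_h\)
grows only like \(\exp(C\sqrt{u/h})\). We may therefore take \(h\) smaller than
the noise level by a factor \(\log^2d\), at the price of a small power of \(d\)
in the variance. Appendix~\ref{app:upper} gives the proof.

\begin{remark}
The joint density of the angles is a Riesz product, the classical device for
extracting the multilinear part of a polynomial. The weights play the role that
added imaginary noise plays in Gaussian measurement-error models
\citep{StefanskiCook1995}. They do not require knowledge of the noise
distribution, which here depends on \(\rho\).
\end{remark}

\section{Global lower bounds and local--global separation}
\label{sec:lower}

No design or regularity condition is needed for the lower bounds.

\begin{theorem}[Global lower bounds]
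\label{thm:lower}
There are universal constants \(c,C>0\) such that the following hold for all
\(d\ge C\) and all \(n\ge1\).

\noindent{\rm(i)} Every fixed rank-one POVM \(\nu\) satisfies
\[
 \Rg(\nu)\ge c\log^2\left(1+\frac{d^{3/2}}{\sqrt n\,\log^2d}\right).
\]

\noindent{\rm(ii)} For adaptive single-copy protocols,
\[
 R_{n,d}^{\mathrm{ad}}\ge c\log^2\left(1+\frac{d^3}{n\log^5d}\right).
\]
\end{theorem}

The proof places a matrix \(\sum_i\xi_ig_ig_i^*\), with Gaussian vectors
\(g_i\), on a subspace of dimension about \(d/2\). The weights range from order
\(h\) to \(k^2h\), where \(k\asymp\log d\). They move along a curve that keeps
their power sums of orders \(2,\ldots,k\) fixed and changes the entropy by order
\(\log(1+dh)\). After \(k\) Gaussian integrations by parts, the derivative of
the mixture likelihood reduces to one remainder of order \(k+1\). For a fixed
POVM, each integration contributes a factor of order \(k^2h\sqrt{n/d}\). The
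remainder is therefore negligible for \(h=c\sqrt{d/n}/\log^2d\), which is the
order of the resolution in \eqref{eq:estimator}. For an adaptive protocol our
bound on this factor is larger by \(\sqrt{\log d}\) when \(h\asymp1/d\). The
construction is in Appendix~\ref{app:priors}, and it is applied in
Appendix~\ref{app:lower}.

\begin{corollary}[Global minimax rate]
\label{cor:rate}
For \(d\ge C\) and \(n\ge1\), every fixed rank-one POVM satisfies
\(\Rg(\nu)\ge c\,\mathfrak r_{n,d}\). If \(\nu\) is \(\kappa\)-regular and
\(d\ge C_\kappa\), then
\[
 \Rg(\nu)\asymp_\kappa\mathfrak r_{n,d}.
\]
\end{corollary}

\begin{proof}
For \(n\ge Cd\), combine Theorem~\ref{thm:lower}(i) with \eqref{eq:song}. For
\(n<Cd\), the second term of \eqref{eq:rate} is bounded and the first is at
least \(c\log^2d\), so Theorem~\ref{thm:lower}(i) suffices. The upper bound is
Theorem~\ref{thm:upper}.
\end{proof}

In particular, a 3-design is optimal up to constants among all fixed
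measurements. The sample size it needs for root mean squared error
\(\delta\in(0,1]\) is of order
\[
 \frac{d^3}{\delta^2\log^4d}+\frac{d\log^2(e/\delta)}{\delta^2}.
\]

\citet{Song2026a} showed that the local risk at radius \(n^{-1/2}\) is
negligible relative to the global risk when \(n\log^2(n/d)\gg d^3\). As
\(d\to\infty\), the separation in fact holds throughout \(n\ge d^2\).

\begin{corollary}[Local--global separation]
For \(d\ge C\), \(n\ge d^2\), and every fixed rank-one POVM,
\[
 \frac{\Rg(\nu)}{R_{n,d}^{\mathrm{loc}}(n^{-1/2};\nu)}
 \ge c\,\frac{n^2}{d^4}\log^2\left(1+\frac{d^{3/2}}{\sqrt n\,\log^2d}\right)
 \ge c'\log^2d.
\]
\end{corollary}

\begin{proof}
On the local class, \(0\le\log d-S(\rho)\le d\norm{\rho-I/d}_F^2\le d^2/n\).
The denominator is therefore at most \(d^4/n^2\), and
Theorem~\ref{thm:lower}(i) gives the first inequality. The middle expression
increases with \(n\) and has order \(\log^2d\) at \(n=d^2\).
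\end{proof}

The same priors apply to the spectrum. The next statement is proved in
Appendix~\ref{app:lower} and should be compared with the upper bound
\(O(d^3/\log^4d)\) of \citet{BST2026}.

\begin{corollary}[Spectrum estimation]
\label{cor:spectrum}
There are universal \(c,C>0\) with the following property for \(d\ge C\).
Suppose that an adaptive single-copy protocol estimates the ordered spectrum of
every state within \(\ell_1\) distance \(c\), with probability at least
\(2/3\). Then \(n\ge cd^3/\log^5d\). If the protocol uses a fixed POVM, then
\(n\ge cd^3/\log^4d\).
\end{corollary}

\section{Conclusion}
\label{sec:conclusion}

The global minimax risk under a projective 3-design has order
\(\mathfrak r_{n,d}\) at every sample size, and no fixed measurement does
better. Unless \(n\) is nearly exponential in \(d\), the risk is governed by
eigenvalues below the resolution \(\sqrt{d/n}/\log^2d\).

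Two questions remain. Condition~\eqref{eq:regular} involves a third moment of
the measurement, so our upper bound does not cover every projective 2-design.
For adaptive protocols, the sample complexity at constant accuracy lies between
\(d^3/\log^5d\) and \(d^3/\log^4d\) up to constants, and we have not closed
this gap. We have also made no attempt to optimize the constants, including the
threshold on \(d\).

\appendix

\section{Probabilistic tools}
\label{app:tools}

For fixed matrices \(A_1,\ldots,A_n\), expanding the power and using
\eqref{eq:weights} gives
\begin{equation}
 \E_\omega\Big(\sum_{t=1}^n\omega_tA_t\Big)^j
 =\sum_{t_1,\ldots,t_j\ \mathrm{distinct}}A_{t_1}\cdots A_{t_j}.
\label{eq:distinct}
\end{equation}

We regard the Hermitian matrices as a real Hilbert space with inner product
\(\tr(AB)\). For a self-adjoint operator
\(\mathcal K=\sum_q\kappa_qE_q\otimes E_q\) on this space, put
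\(\sV(\mathcal K)=\sum_q\kappa_qE_q^2\). The map \(\sV\) is linear and order
preserving, and \(\sV(\Id)=dI\) for matrices of size \(d\). A centered random
matrix \(A\) with covariance operator \(\mathcal K\) satisfies
\(\E A^2=\sV(\mathcal K)\).

We use four known results. In the first three, all matrices are Hermitian of
size at most \(d\).

\medskip\noindent
(T1) Let \(G\) be centered Gaussian with covariance operator \(\mathcal K\),
where \(\norm{\sV(\mathcal K)}\le\sigma^2\) and \(\norm{\mathcal K}\le v^2\).
By \citet[Corollary~2.2]{BBvH2023} and Gaussian concentration,
\[
 (\E\norm G^p)^{1/p}\le2\sigma+C\{(\sigma v)^{1/2}\log^{3/4}d+v\sqrt p\},
 \qquad p\ge1.
\]

\noindent
(T2) Let \(W\) be a sum of independent centered matrices of norm at most \(R\),
and let the covariance operator of \(W\) obey the bounds in (T1). By (T1) and
\citet[Corollary~2.7]{BvH2024}, with probability at least \(1-2de^{-y}\),
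\[
 \norm W\le2\sigma+C\{(\sigma v)^{1/2}\log^{3/4}d+v\sqrt y
 +R^{1/3}\sigma^{2/3}y^{2/3}+Ry\}.
\]

\noindent
(T3) Let \(W\) be a finite sum of martingale differences of norm at most \(R\),
whose conditional second moments sum to at most \(\sigma^2I\). Then
\(\norm W\le C(\sigma\sqrt y+Ry)\) with probability at least \(1-2de^{-y}\)
\citep{Tropp2011}.

\medskip\noindent
(T4) A polynomial \(F\) of degree at most \(r\) in any number of Gaussian
variables satisfies \((\E|F|^p)^{1/p}\le C_{p,r}\E|F|\)
\citep[Chapter~5]{Janson1997}.

\section{Proof of the global upper bound}
\label{app:upper}

\begin{lemma}
\label{lem:fh}
Let \(\rho\in\Theta_d\) and \(0<h\le1/2\). Then
\[
 \abs{S(\rho)-\tr f_h(\rho)}\le C\log(1+dh),
 \qquad
 \norm{f_h'(\rho)}\le C\log(1/h).
\]
If \(u\ge h\) and \(E,E'\) are complex matrices of norm at most \(u\), then
\begin{equation}
 \norm{f_h'(\rho+E)-f_h'(\rho+E')}_1
 \le\frac{Cd}u\,e^{7\sqrt{u/h}}\norm{E-E'}.
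\label{eq:lipschitz}
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues of \(\rho\) satisfy \(\sum_i\min(\lambda_i,y)\le\min(1,dy)\).
Hence
\[
 0\le S(\rho)-\tr f_h(\rho)
 \le\int_0^\infty\min(1,dhy)\min(1,y^{-2})\,\frac{dy}y\le C\log(1+dh).
\]

For \(|\zeta|\ge1\) we have \(|J(\zeta)|\le\exp(4|\Im\sqrt\zeta|)\), and
\(\{J(\zeta)-1\}/\zeta\) is bounded on the unit disc. Moreover,
\(|\Im\sqrt\zeta|^2=(|\zeta|-\Re\zeta)/2\) is at most the distance from
\(\zeta\) to \([0,\infty)\). Therefore
\begin{equation}
 |f_h''(z)|\le\frac Ch
 \exp\left\{4\sqrt{\operatorname{dist}(z,[0,\infty))/h}\right\}.
\label{eq:growth}
\end{equation}
The formula \(f_h'(x)=-1-\log x-\int_x^\infty J(y/h)\,dy/y\) shows that
\(|f_h'(x)+\log(x+h)|\le C\) for \(x\ge h\). By \eqref{eq:growth}, this bound
extends to \(0\le x\le h\). The second claim follows.

For the last claim, let \(\Gamma\) be the boundary of the \(2u\)-neighborhood
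of \([0,1]\) in \(\C\), and put \(\eta(z)=f_h'(z)+\log(z+3u)\). This function
is holomorphic on and inside \(\Gamma\), and \(|\eta|\le C+\log(3u/h)\) on
\([0,1]\). Integrating \(\eta'\) along a segment of length \(2u\) gives
\[
 \sup_\Gamma|\eta|\le C(u/h)e^{4\sqrt{2u/h}}\le Ce^{7\sqrt{u/h}}.
\]
The contour encloses the spectra of \(\rho+E\) and \(\rho+E'\). For
\(z\in\Gamma\), a Neumann series gives
\(\|(z-\rho-E)^{-1}\|_F\le2\|(z-\rho)^{-1}\|_F\), and likewise for \(E'\).
Cauchy's formula and the resolvent identity now yield
\begin{align*}
 \norm{\eta(\rho+E)-\eta(\rho+E')}_1
 &\le C\sup_\Gamma|\eta|\,\norm{E-E'}
 \sum_{i=1}^d\oint_\Gamma\frac{|dz|}{|z-\lambda_i|^2}\\
 &\le\frac{Cd}u\,e^{7\sqrt{u/h}}\norm{E-E'}.
\end{align*}
Finally,
\[
 \log(\rho+E+3u)-\log(\rho+E'+3u)
 =\int_{3u}^\infty(\rho+E'+y)^{-1}(E-E')(\rho+E+y)^{-1}\,dy.
\]
Both resolvents have norm at most \((y-u)^{-1}\), so this matrix has trace norm
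at most \(d\norm{E-E'}/(2u)\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
In this proof constants may depend on \(\kappa\). If \(n<d^{2.9}\), then
\(\mathfrak r_{n,d}\ge c\log^2d\), while the loss never exceeds \(\log^2d\).
Assume therefore that \(n\ge d^{2.9}\). Put \(\tau=\sqrt{d/n}\le d^{-0.95}\),
and take \(d\) large enough that \(h\le\tau\). Extend the sample to an infinite
sequence, so that \(T\) is always defined. Since \(\Pr(N>n)\le e^{-n/6}\),
\begin{equation}
 \E_\rho\{\widehat S-S(\rho)\}^2\le\E|T-S(\rho)|^2+e^{-n/6}\log^2d.
\label{eq:clip}
\end{equation}
The last term is at most \(Cd/n\).

\emph{Mean.} By \eqref{eq:distinct},
\[
 \E\widehat\rho^{\,j}=(2/n)^j\,\E\{N(N-1)\cdots(N-j+1)\}\,\rho^j=\rho^j.
\]
By \eqref{eq:growth} and Cauchy's estimates, the Taylor coefficients \(c_j\) of
\(f_h\) satisfy \(\sum_j|c_j|r^j\le C_he^r\). Also
\(\norm{\widehat\rho}\le4\kappa dN/n\), and \(N\) has all exponential moments.
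Thus \(T\) is square integrable, its series can be integrated term by term, and
\(\E T=\tr f_h(\rho)\).

\emph{Size of the noise.} Put \(u=\tau+\norm{\widehat\rho-\rho}\). We claim
that
\begin{equation}
 \Pr(u>C_1a\tau)\le Cd^{-a},\qquad a\ge1,
\label{eq:tail}
\end{equation}
with \(C_1\) independent of \(K\). Write
\[
 \widehat\rho-\rho=\frac2n\sum_{t\le N}\{(\Re\omega_t)X_t-\rho\}
 +\frac{2i}n\sum_{t\le N}(\Im\omega_t)X_t+\left(\frac{2N}n-1\right)\rho,
\]
and let \(y=(a+1)\log d\). With probability at least \(1-2e^{-y}\), we have
\(|N-n/2|\le C(\sqrt{ny}+y)\). On this event \(N\le Can\), and the last term has
norm at most \(Ca\tau\). Given such an \(N\), condition \eqref{eq:regular}
allows us to apply (T2) to each of the two sums with
\[
 v^2=Ca/n,\qquad \sigma^2=dv^2=Ca\tau^2,\qquad R=C\tau^2.
\]
Since \(\tau\le d^{-0.95}\), every term in (T2) is at most \(Ca\tau\). This
proves \eqref{eq:tail}.

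Choose \(K=56^2C_1\). Then \(u\le C_1a\tau\) implies
\(14\sqrt{u/h}\le(a/4)\log d\), and so
\begin{equation}
 \E e^{14\sqrt{u/h}}\le d^{1/4}+C\sum_{a=1}^\infty d^{(a+1)/4-a}\le Cd^{1/4}.
\label{eq:expmoment}
\end{equation}

\emph{Variance.} Let \(\Delta=2\omega X/n\) be one more independent summand.
The Poincar\'e inequality for Poisson processes
\citep[Theorem~18.7]{LastPenrose2017}, applied to the real and imaginary parts
of \(T\), states that
\[
 \E|T-\E T|^2\le\frac n2\,
 \E\abs{\tr f_h(\widehat\rho+\Delta)-\tr f_h(\widehat\rho)}^2.
\]
The increment equals \(\int_0^1\tr\{f_h'(\widehat\rho+s\Delta)\Delta\}\,ds\),
and \(\norm\Delta\le4\kappa\tau^2\le\tau\). By \eqref{eq:lipschitz} and
\(u\ge\tau\), it differs from \(\tr\{f_h'(\widehat\rho)\Delta\}\) by at most
\(Cd\tau^3e^{7\sqrt{u/h}}\). The last bound in \eqref{eq:regular} extends to
complex \(O\) by splitting \(O\) into Hermitian and skew-Hermitian parts. Hence
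\[
 \E\abs{\tr\{f_h'(\widehat\rho)\Delta\}}^2
 \le\frac C{n^2}\E\norm{f_h'(\widehat\rho)}_F^2.
\]
Lemma~\ref{lem:fh} gives
\(\norm{f_h'(\widehat\rho)}_F\le C\sqrt d\log(1/h)+Cde^{7\sqrt{u/h}}\).
Combining these bounds with \eqref{eq:expmoment} and \(n\ge d^{2.9}\),
\[
 \E|T-\E T|^2
 \le C\frac dn\log^2\frac1h+C\left(\frac{d^2}n+\frac{d^5}{n^2}\right)d^{1/4}
 \le C\frac dn\log^2\frac nd+C\frac{d^{2.35}}n.
\]
The last term is at most \(C\min\{1,d^3/(n\log^4d)\}\le C\mathfrak r_{n,d}\).
By Lemma~\ref{lem:fh}, the squared bias is at most
\(C\log^2(1+dh)\le C\mathfrak r_{n,d}\). Substitution in \eqref{eq:clip}
completes the proof.
\end{proof}

\section{The two-prior construction}
\label{app:priors}

In this appendix and the next, \(d\) exceeds a universal constant. The symbol
\(o(1)\) denotes a quantity that tends to zero as \(d\to\infty\), uniformly in
all other parameters. Fix \(0<h\le d^{-19/20}\), and put
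\[
 D=\lfloor d/2\rfloor,\qquad k=\lceil4\log d\rceil,\qquad
 b=\tfrac14\min(h,1/D),\qquad \bar x=k^2h.
\]
Then
\begin{equation}
 4\le h/b\le4d^{1/20},\qquad Db\log(h/b)\ge c\log(1+dh).
\label{eq:scales}
\end{equation}
The second inequality is checked separately for \(h\le1/D\) and \(h>1/D\).

Let \(V\subset\C^d\) be a subspace of dimension \(D\), with projector \(\Pi\).
Let \(Q\) be an orthogonal projection on the space of Hermitian matrices on
\(V\) such that
\begin{equation}
 Q(I_V)=I_V,\qquad \theta:=\norm{\sV(Q)}\le6\log^3d.
\label{eq:Q}
\end{equation}
Call a state \emph{admissible} if it has the form
\begin{equation}
 \rho=Y\oplus\frac{1-Db}{d-D}I_{V^\perp},
 \qquad Y\succeq\frac b4I_V,\qquad \tr Y=Db.
\label{eq:admissible}
\end{equation}
For an admissible state and a given protocol, define the matrices on \(V\)
\[
 A_t=\frac{(\Id-Q)(\Pi P_t\Pi)}{\tr(\rho P_t)},
 \qquad
 U_j=\sum_{t_1,\ldots,t_j\ \mathrm{distinct}}A_{t_1}\cdots A_{t_j}.
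\]
For Corollary~\ref{cor:spectrum} we also track
\(\Psi(\rho)=b\sum_i\log\max\{\lambda_i(\rho),b/4\}\), which is a
\(4\)-Lipschitz function of the spectrum in \(\ell_1\).

\begin{proposition}
\label{prop:priors}
Suppose that every admissible state satisfies
\begin{equation}
 \E_\rho\norm{U_j}\le d\left(\frac D{e\bar x}\right)^j,
 \qquad1\le j\le k+1.
\label{eq:hyp}
\end{equation}
Then there are priors \(\pi_0,\pi_1\) on \(\Theta_d\) with the following
properties.

\noindent{\rm(a)} The two mixture laws of the record have total variation
distance \(o(1)\).

\noindent{\rm(b)} With \(\pi_s\)-probability \(1-o(1)\), we have
\(S(\rho)=S_s+o(Db)\) and \(\Psi(\rho)=\Psi_s+o(Db)\), where the numbers
\(S_s,\Psi_s\) satisfy
\[
 S_0-S_1\ge cDb\log(h/b),\qquad \Psi_0-\Psi_1\ge cDb.
\]
Consequently, every estimator of the entropy has worst-case risk at least
\(c\log^2(1+dh)\).
\end{proposition}

We first construct the curve of weights. For distinct \(x_1,\ldots,x_k\), let
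\(\ell_a(x)=\prod_{a'\ne a}x_{a'}/(x_{a'}-x_a)\) be the value at zero of the
\(a\)th Lagrange polynomial. Interpolating the monomials and the function
\(x\mapsto1/(x+\zeta)\) gives
\begin{equation}
 \sum_a\ell_ax_a^j=\mathbf 1\{j=0\}\quad(0\le j<k),
 \qquad
 \frac1\zeta-\sum_a\frac{\ell_a}{x_a+\zeta}
 =\frac1\zeta\prod_a\frac{x_a}{x_a+\zeta}.
\label{eq:lagrange}
\end{equation}

\begin{lemma}[Moment-preserving curve]
\label{lem:curve}
There are positive integers \(m_1,\ldots,m_k\) with \(\sum_am_a\le D\), a
number \(w\asymp Db\), and a smooth curve \(x:[0,1]\to(0,\bar x]^k\) with
distinct coordinates, such that \(m_a\dot x_a=w\ell_a(x)\) and
\[
 \sum_am_ax_a\le\frac{Db}2,\qquad
 \sum_am_a|\dot x_a|\le Db,\qquad
 \sum_a\frac1{x_a}\le\frac4h.
\]
\end{lemma}

\begin{proof}
Let \(y_1,\ldots,y_k\) list the integers \(2\) and \(3\) and the squares
\(1,4,\ldots,r^2\), where \(r=k-2\). For \(1\le i\le r\),
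\[
 \prod_{j\le r,\ j\ne i}\frac{j^2}{|j^2-i^2|}
 =\frac{2(r!)^2}{(r-i)!\,(r+i)!}\le2.
\]
At the node \(i^2\), the nodes \(2\) and \(3\) contribute the further factor
\(6/|(i^2-2)(i^2-3)|\le Ci^{-4}\). At a node \(y_a\in\{2,3\}\), the value
\(|\ell_a(y)|\) is bounded, because \(\prod_j|1-y_a/j^2|\) converges to a
positive limit. Hence \(|\ell_a(y)|\le Cy_a^{-2}\) for all \(a\).

We have \(\sum_ay_a^{-1}<5/2\). Since \(|i^2-j^2|\ge(i-j)^2\), we also have
\(\sum_{a'\ne a}|y_{a'}-y_a|^{-1}\le C\). On the box
\(\mathcal B=\{x:\max_a|x_a/h-y_a|\le1/4\}\), the factor of \(|\ell_a(x)|\)
indexed by \(a'\) is at most \(\exp\{(4y_{a'})^{-1}+|y_{a'}-y_a|^{-1}\}\) times
its value at \(y\). It follows that \(|\ell_a(x)|\le C_0y_a^{-2}\) on
\(\mathcal B\), with \(C_0\) universal.

Set
\[
 M=\frac{Db}{8h},\qquad m_a=\lceil My_a^{-2}\rceil,\qquad
 w=\frac{Mh}{4C_0}=\frac{Db}{32C_0}.
\]
Solve \(\dot x_a=w\ell_a(x)/m_a\) with \(x(0)=hy\). On \(\mathcal B\) we have
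\(|\dot x_a|\le h/4\), so the solution exists and stays in \(\mathcal B\) up to
time one. By \eqref{eq:scales}, \(Dd^{-1/20}/32\le M\le D/32\), and thus
\(M\ge2k^3\) for large \(d\). Therefore
\[
 \sum_am_a\le2M+k\le D,\qquad
 \sum_am_ax_a\le\tfrac54h\left(\tfrac52M+k^3\right)\le4Mh=\frac{Db}2.
\]
Finally, \(\sum_am_a|\dot x_a|\le2C_0w\le Db\), and \(x_a\ge3hy_a/4\) gives the
last bound.
\end{proof}

Take disjoint index sets \(I_a\) of sizes \(m_a\), and write
\(\xi_i(s)=x_a(s)\) for \(i\in I_a\). Let the \(g_i\) be independent circular
complex Gaussian vectors in \(V\) with covariance \(I_V/D\). In the rest of this
appendix, \(\E\) without a subscript refers to these vectors. Define
\[
 W_a=\sum_{i\in I_a}\left(g_ig_i^*-\frac{I_V}D\right),\qquad
 \Xi_s=\sum_ax_a(s)W_a,\qquad Y_s=bI_V+\Xi_s.
\]
By Lemma~\ref{lem:curve},
\begin{equation}
 Y_s\succeq\frac b2I_V+\sum_i\xi_ig_ig_i^*.
\label{eq:positive}
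\end{equation}
Let \(\rho_s\) be the matrix in \eqref{eq:admissible} with \(Y=Y_s-Q\Xi_s\). A
cutoff ensures that it is a state. We write \(\nabla_i\) for the vector of
Wirtinger derivatives \(\partial/\partial g_{ip}\), \(1\le p\le D\).

\begin{lemma}[Cutoff]
\label{lem:cutoff}
There is a smooth function \(\chi(g)\in[0,1]\), not depending on \(s\), such
that \(\Pr(\chi<1)=o(1)\) and \(\E\norm{\nabla_i\chi}\le d^{-4}\) for all
\(i\). On its support, for all \(i\) and \(s\), we have \(\norm{g_i}^2\le2\) and
\(\norm{Q\Xi_s}\le bd^{-1/10}\), and \(\rho_s\) is an admissible state.
\end{lemma}

\begin{proof}
The matrices \(G_i=Q(g_ig_i^*-I_V/D)\) are independent and centered. Since
\(\Var(g_i^*Og_i)=\norm O_F^2/D^2\), we have \(\E G_i^2=\sV(Q)/D^2\). By (T4),
\(\E\tr G_i^4\le\E\norm{G_i}_F^4\le C\theta^2/D^2\). Using
\(\tr(ABAB)\le\tr(A^2B^2)\) for Hermitian \(A,B\), and \(m_a\le D\), we get
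\[
 \E\tr(QW_a)^4\le\sum_{i\in I_a}\E\tr G_i^4
 +3\sum_{i,j\in I_a,\ i\ne j}\tr(\E G_i^2\,\E G_j^2)\le\frac{C\theta^2}D.
\]
Hence the nonnegative polynomial of degree eight
\[
 F=D^{4/5}\sum_a\tr(QW_a)^4+\sum_i(\norm{g_i}^2-1)^4
\]
satisfies \(\E F\le Ck\theta^2D^{-1/5}+C/D\le d^{-1/6}\). By (T4) with
\(p=60\), we have \(\Pr(F>1/2)\le Cd^{-10}\).

Let \(\chi=\chi_0(F)\), where \(\chi_0\) is a fixed smooth function with values
in \([0,1]\) that equals one on \([0,1/2]\) and zero on \([1,\infty)\). On
\(\{F\le1\}\) we have \(\norm{g_i}^2\le2\), so \(\norm{W_a}_F\le3D\) and
\(\norm{\nabla_iF}\le Cd^4\). Thus \(\E\norm{\nabla_i\chi}\le Cd^{-6}\). On the
same set \(\norm{QW_a}\le D^{-1/5}\), and \eqref{eq:scales} gives
\(\norm{Q\Xi_s}\le k\bar xD^{-1/5}\le bd^{-1/10}\). Admissibility follows from
\eqref{eq:positive} and the fact that \((\Id-Q)\Xi_s\) is traceless.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:priors}]
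Let \(\pi_s\) be the law of \(\rho_s\) when the Gaussian distribution of \(g\)
is reweighted by \(\chi/\E\chi\). Both parts of the proof use the
integration-by-parts formula
\begin{equation}
 \E\{\overline{g_{ip}}\,H(g)\}=\frac1D\,\E\frac{\partial H}{\partial g_{ip}}.
\label{eq:ibp}
\end{equation}

\emph{Step 1: total variation.} Fix a record. The likelihood
\eqref{eq:likelihood} at \(\rho_s\) equals \(L(\Xi_s)\), where
\[
 L(\Xi)=\prod_{t=1}^n\Big[c_t+d\tr\{\Xi\,(\Id-Q)(\Pi P_t\Pi)\}\Big]
\]
and \(c_t\) depends on neither \(s\) nor \(g\). Regard \(L\) as a polynomial in
the entries of a complex matrix \(\Xi\). Let \(\partial\) be the matrix of
operators \(\partial_{pq}=\partial/\partial\Xi_{qp}\), and let \(L_j\) be the
matrix \(\partial^jL\) evaluated at \(\Xi_s\). Each factor of \(L\) is affine
and can be differentiated only once. On the support of \(\chi\) we therefore
have \(L_j=L(\Xi_s)U_j\), with \(U_j\) computed at \(\rho_s\). Writing \(\int\)
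for integration over records under the reference law, we obtain
\begin{equation}
 \int\norm{L_j}=\E_{\rho_s}\norm{U_j}\le d\left(\frac D{e\bar x}\right)^j,
 \qquad1\le j\le k+1.
\label{eq:Lj}
\end{equation}

On functions of \(\Xi_s\), the chain rule reads
\(\partial/\partial g_{ip}=\xi_i\sum_r\overline{g_{ir}}\,\partial_{rp}\).
Applying \eqref{eq:ibp} to the factor \(\overline{g_{ip}}\) in
\(g_i^*L_jg_i=\sum_{p,q}\overline{g_{ip}}(L_j)_{pq}g_{iq}\) gives
\begin{equation}
 \E(\chi\,g_i^*L_jg_i)
 =\frac1D\E(\chi\tr L_j)
 +\frac{\xi_i}D\E(\chi\,g_i^*L_{j+1}g_i)
 +\frac1D\E\{(\nabla_i\chi)^{\mathsf T}L_jg_i\}.
\label{eq:recursion}
\end{equation}
The unnormalized mixture density \(p_s=\E\{\chi L(\Xi_s)\}\) has derivative
\[
 \dot p_s=\sum_i\dot\xi_i\,\E\{\chi(g_i^*L_1g_i-D^{-1}\tr L_1)\}.
\]
Substitute \eqref{eq:recursion} for \(j=1,\ldots,k\) in turn. The terms in
\(\tr L_1\) cancel. For \(2\le j\le k\), the coefficient of
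\(\E(\chi\tr L_j)\) is
\[
 D^{-j}\sum_i\dot\xi_i\xi_i^{j-1}=D^{-j}w\sum_a\ell_ax_a^{j-1}=0
\]
by \eqref{eq:lagrange}. What remains is the exact identity
\[
 \dot p_s=\sum_i\dot\xi_i\Big[
 \Big(\frac{\xi_i}D\Big)^k\E(\chi\,g_i^*L_{k+1}g_i)
 +\frac1D\sum_{j=1}^k\Big(\frac{\xi_i}D\Big)^{j-1}
 \E\{(\nabla_i\chi)^{\mathsf T}L_jg_i\}\Big].
\]
Take absolute values and integrate over records before integrating over \(g\).
By \eqref{eq:Lj} and Lemmas~\ref{lem:curve} and~\ref{lem:cutoff},
\[
 \int|\dot p_s|\le C\,Db\cdot\frac{dD}{\bar x}\,(e^{-k}+d^{-4})\le\frac Cd.
\]
Since \(\E\chi=1-o(1)\) does not depend on \(s\), integration over
\(s\in[0,1]\) proves (a).

\emph{Step 2: separation of the means.} Let \(\varphi_1(y)=y\log(y/b)-y\) and
\(\varphi_2(y)=-b\log y\). On admissible states, \(S(\rho)+\tr\varphi_1(Y)\)
and \(\Psi(\rho)+\tr\varphi_2(Y)\) are constant. Put
\(\psi_l(s)=\E\tr\varphi_l(Y_s)\) and \(R_u=(Y_s+u)^{-1}\) for \(u\ge0\). Since
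\(\log(y/b)=\int_0^\infty\{(b+u)^{-1}-(y+u)^{-1}\}\,du\) and
\(\E\dot\Xi_s=0\),
\begin{equation}
 \psi_1'(s)=-\int_0^\infty\E\tr(\dot\Xi_sR_u)\,du,
 \qquad
 \psi_2'(s)=-b\,\E\tr(\dot\Xi_sR_0).
\label{eq:psi}
\end{equation}

Fix \(s\) and \(u\). Write \(\widehat q=D^{-1}\tr R_u\), \(q=\E\widehat q\),
and \(\gamma_i=g_i^*R_ug_i\). We have
\(\partial R_u/\partial g_{ip}=-\xi_iR_ue_pg_i^*R_u\), where \(e_p\) is the
\(p\)th basis vector. Thus \eqref{eq:ibp} gives
\(\E\gamma_i=q-\xi_i\E(\widehat q\gamma_i)\), that is,
\[
 \E\gamma_i=\frac{q-\xi_i\Cov(\widehat q,\gamma_i)}{1+\xi_iq}.
\]
By \eqref{eq:positive}, \(\norm{R_u}\le2/(b+u)\), so
\(\E\gamma_i^2\le C/(b+u)^2\). By eigenvalue interlacing, replacing one vector
\(g_i\) changes \(\tr R_u\) by at most \(2/(b+u)\). There are at most \(D\)
vectors, so the Efron--Stein inequality gives
\(\Var\widehat q\le C/\{D(b+u)^2\}\). Hence
\(|\Cov(\widehat q,\gamma_i)|\le CD^{-1/2}(b+u)^{-2}\).

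With \(\zeta=1/q\), identity \eqref{eq:lagrange} yields
\[
 \sum_i\dot\xi_i\left(q-\frac q{1+\xi_iq}\right)
 =\frac w\zeta\prod_a\frac{x_a}{x_a+\zeta}\ge\frac w\zeta e^{-4\zeta/h}.
\]
Since \(\E\tr Y_s=Db\), Jensen's inequality gives \(\zeta\le b+u\). Using
\(\sum_i|\dot\xi_i|\le Cw\), we conclude that
\[
 -\E\tr(\dot\Xi_sR_u)=\sum_i\dot\xi_i(q-\E\gamma_i)
 \ge w\left\{\frac{e^{-4(b+u)/h}}{b+u}-\frac{C\bar x}{\sqrt D\,(b+u)^2}\right\}.
\]
By \eqref{eq:scales}, \(\bar x/(b\sqrt D)=o(1)\). Substitution in
\eqref{eq:psi} gives \(\psi_1'\ge w\{e^{-4}\log(h/b)-o(1)\}\) and
\(\psi_2'\ge w\{e^{-1}-o(1)\}\). As \(h/b\ge4\),
\begin{equation}
 \psi_1(1)-\psi_1(0)\ge cDb\log(h/b),\qquad
 \psi_2(1)-\psi_2(0)\ge cDb.
\label{eq:gap}
\end{equation}

\emph{Step 3: concentration.} For \(l=1,2\) and \(y\ge b/2\), we have
\(\varphi_l'(y)^2\le8y/b\). Also
\(\E\tr Y_s^2=Db^2+\sum_i\xi_i^2\le2D\bar x^2\). The Gaussian Poincar\'e
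inequality and \eqref{eq:positive} give
\[
 \Var\{\tr\varphi_l(Y_s)\}
 \le\frac CD\sum_i\xi_i^2\,\E\{g_i^*\varphi_l'(Y_s)^2g_i\}
 \le\frac{C\bar x}{Db}\E\tr Y_s^2\le\frac{C\bar x^3}b=o(D^2b^2).
\]
On the support of \(\chi\), the spectra of \(Y_s\) and \(Y_s-Q\Xi_s\) lie in
\([b/4,3D\bar x]\), where \(|\varphi_l'|\le C\log d\). By Weyl's inequality,
\[
 \abs{\tr\varphi_l(Y_s-Q\Xi_s)-\tr\varphi_l(Y_s)}
 \le CDb\,d^{-1/10}\log d=o(Db).
\]
The reweighting density is at most \(1+o(1)\). Chebyshev's inequality and
\eqref{eq:gap} now prove (b).

\emph{Step 4: the risk bound.} Let \(\widehat S\) have worst-case risk \(R\),
and compare it with the threshold \((S_0+S_1)/2\). By (b), this test errs with
probability at most \(16R/(S_0-S_1)^2+o(1)\) under each prior. By (a), the two
error probabilities sum to at least \(1-o(1)\). Hence \(R\ge c(S_0-S_1)^2\),
and \eqref{eq:scales} completes the proof.
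\end{proof}

\section{Proof of the global lower bounds}
\label{app:lower}

It remains to choose \(V\) and \(Q\) and to verify \eqref{eq:hyp}. Put
\(\alpha_z=\tr(\Pi P_z)\) and \(B_z=\Pi P_z\Pi-\alpha_zI_V/D\). Then
\(B_z^2\preceq\alpha_z(\Pi P_z\Pi+\alpha_zD^{-2}I_V)\). With the convention
\(0/0=0\), every rank-one POVM therefore satisfies
\begin{equation}
 \norm{B_z}\le\alpha_z\le1,\qquad
 \int B_z\,\nu(dz)=0,\qquad
 d\int\frac{B_z^2}{\alpha_z}\,\nu(dz)\preceq\left(1+\frac1D\right)I_V.
\label{eq:B}
\end{equation}
In the next two lemmas, \(h\le d^{-19/20}\) as before, and \(c_0\le1\) is a
sufficiently small universal constant.

\begin{lemma}[Fixed measurements]
\label{lem:fixed}
Let \(\nu\) be a fixed rank-one POVM, and let
\(h\le c_0\sqrt{d/n}/\log^2d\). Then there are \(V\) and \(Q\) for which
\eqref{eq:Q} and \eqref{eq:hyp} hold.
\end{lemma}

\begin{proof}
As in \citet{Song2026a}, we select the subspace by averaging over rotations.
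Put \(\beta_z=1-\alpha_z\). For Haar-distributed \(V\) and fixed \(z\), this
variable is \(\operatorname{Beta}(d-D,D)\). Hence \(\E\beta_z^{-2}\le C\) and
\(\Pr(\beta_z<1/4)\le Ce^{-cd}\). By the Cauchy--Schwarz inequality and
Tonelli's theorem, some \(V\) satisfies
\[
 \int\beta_z^{-1}\mathbf 1\{\beta_z<1/4\}\,\nu(dz)\le d^{-2}.
\]
Fix this \(V\) and define
\[
 \mathcal C=d^2\int\beta_z^{-1}\,B_z\otimes B_z\,\nu(dz).
\]
Splitting the integral at \(\beta_z=1/4\) and using \eqref{eq:B} gives
\(\norm{\sV(\mathcal C)}\le4d(1+1/D)+1\le5d\). Note that
\(\mathcal C(I_V)=0\).

Let \(\Lambda=d/\log^3d\). Let \(Q\) project onto the span of \(I_V\) and the
eigenvectors of \(\mathcal C\) with eigenvalue greater than \(\Lambda\). Then
\(Q\preceq D^{-1}I_V\otimes I_V+\mathcal C/\Lambda\), which gives
\eqref{eq:Q}. The operator \(\mathcal C'=(\Id-Q)\mathcal C(\Id-Q)\) satisfies
\(\mathcal C'\preceq\mathcal C\) and \(\norm{\mathcal C'}\le\Lambda\). Let \(G\)
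be a centered Gaussian matrix with covariance operator \(\mathcal C'\). By (T1)
with \(\sigma^2=5d\) and \(v^2=\Lambda\),
\begin{equation}
 \E\norm G^{2j}\le(Cd)^j,\qquad1\le j\le k+1.
\label{eq:G}
\end{equation}

Under an admissible state, the \(A_t\) are independent and identically
distributed. They are centered by \eqref{eq:B}, because
\((\Id-Q)(\Pi P_z\Pi)=(\Id-Q)B_z\). Since
\[
 \tr(\rho P_z)\ge\frac{1-Db}{d-D}\beta_z\ge\frac{\beta_z}d,
\]
their covariance operator \(\mathcal K\) satisfies
\(\mathcal K\preceq\mathcal C'\).

Fix indices \(p,q\), and let \(\mathcal T\) be the symmetrization of the
multilinear form \((O_1,\ldots,O_j)\mapsto(O_1\cdots O_j)_{pq}\). Then
\[
 (U_j)_{pq}=j!\sum_{t_1<\cdots<t_j}\mathcal T(A_{t_1},\ldots,A_{t_j}),
\]
and the summands are orthogonal. Hence
\[
 \E_\rho|(U_j)_{pq}|^2
 =(j!)^2\binom nj\langle\mathcal T,\mathcal K^{\otimes j}\mathcal T\rangle
 \le n^jj!\,\langle\mathcal T,(\mathcal C')^{\otimes j}\mathcal T\rangle
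 \le n^j\,\E|(G^j)_{pq}|^2.
\]
The last step holds because
\(j!\langle\mathcal T,(\mathcal C')^{\otimes j}\mathcal T\rangle\) is the
squared \(L^2\) norm of the projection of
\((G^j)_{pq}=\mathcal T(G,\ldots,G)\) onto the \(j\)th Wiener chaos. Summing
over \(p,q\) and using \eqref{eq:G} gives
\(\E_\rho\norm{U_j}\le\sqrt D\,(C\sqrt{nd})^j\). For small \(c_0\) we have
\(C\sqrt{nd}\le D/(ek^2h)\), and \eqref{eq:hyp} follows.
\end{proof}

\begin{lemma}[Adaptive protocols]
\label{lem:adaptive}
Let \(\max(dh,d^2h^2)\le c_0d^3/(n\log^5d)\). Let \(V\) be arbitrary, and let
\(Q\) project onto the span of \(I_V\). Then \eqref{eq:Q} and \eqref{eq:hyp}
hold for every adaptive protocol.
\end{lemma}

\begin{proof}
Here \(\sV(Q)=I_V/D\), so \eqref{eq:Q} holds. If the outcome at step \(t\) is
\(z\), then \(A_t=B_z/\tr(\rho P_z)\). An admissible state is positive definite
and satisfies \(\tr(\rho P_z)\ge b\alpha_z/4\). Applying \eqref{eq:B} to the
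POVM chosen at step \(t\) gives
\[
 \norm{A_t}\le\frac4b,\qquad
 \E_\rho(A_t\mid\text{past})=0,\qquad
 \E_\rho(A_t^2\mid\text{past})\preceq\frac8bI_V.
\]
For fixed weights of modulus two, apply (T3) to \(\sum_t(\Re\omega_t)A_t\) and
to \(\sum_t(\Im\omega_t)A_t\), and integrate the tail bounds. Together with
\eqref{eq:distinct}, this yields
\[
 \E_\rho\norm{U_j}\le\E_\omega\E_\rho\Big\|\sum_t\omega_tA_t\Big\|^j
 \le\left\{C\sqrt{\frac{nk}b}+\frac{Ck}b\right\}^j,
 \qquad1\le j\le k+1.
\]
It suffices to show that each term in braces is at most \(D/(2ek^2h)\). For the
second term this follows from \eqref{eq:scales}. For the first it amounts to
\(h^2/b\le cD^2/(nk^5)\). Since \(h^2/b=4\max(h,Dh^2)\), this holds when
\(c_0\) is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose first that \(n\ge d^{2.9}\). For (i), take
\(h=c_0\sqrt{d/n}/\log^2d\). For (ii), take \(dh=c_0\min(\mu,\sqrt\mu)\) with
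\(\mu=d^3/(n\log^5d)\), and note that \(\log(1+dh)\ge c\log(1+\mu)\). In both
cases \(h\le d^{-19/20}\). The two bounds follow from
Proposition~\ref{prop:priors}, combined with Lemma~\ref{lem:fixed} and
Lemma~\ref{lem:adaptive}, respectively.

At \(n=\lceil d^{2.9}\rceil\), both bounds are at least \(c\log^2d\). By
monotonicity, the risks are at least \(c\log^2d\) for every smaller \(n\). The
two squared logarithms in the theorem never exceed \(C\log^2d\), so the bounds
hold for these \(n\) as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectrum}]
Take \(h=1/d\), so that \(Db\ge1/12\). Proposition~\ref{prop:priors} applies to
every adaptive protocol with \(n\le c_0d^3/\log^5d\), and to every fixed POVM
with \(n\le c_0^2d^3/\log^4d\). An estimate of the spectrum within \(\ell_1\)
distance \(c\) determines \(\Psi(\rho)\) within \(4c\). For small \(c\),
part (b) of the proposition then gives a test between \(\pi_0\) and \(\pi_1\)
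whose error probabilities sum to at most \(2/3+o(1)\). This contradicts
part (a).
\end{proof}

\begin{thebibliography}{99}

\bibitem[Bakshi et~al.(2026)]{BST2026}
Bakshi, A., Singh, A.~V. and Tan, X. (2026).
Optimal spectrum estimation. arXiv:2609.30171.

\bibitem[Bandeira et~al.(2023)]{BBvH2023}
Bandeira, A.~S., Boedihardjo, M.~T. and van Handel, R. (2023).
Matrix concentration inequalities and free probability.
\emph{Invent. Math.} \textbf{234}, 419--487.

\bibitem[Brailovskaya and van Handel(2024)]{BvH2024}
Brailovskaya, T. and van Handel, R. (2024).
Universality and sharp matrix concentration inequalities.
\emph{Geom. Funct. Anal.} \textbf{34}, 1734--1838.

\bibitem[Cai and Low(2011)]{CaiLow2011}
Cai, T.~T. and Low, M.~G. (2011).
Testing composite hypotheses, Hermite polynomials and optimal estimation of a
nonsmooth functional. \emph{Ann. Statist.} \textbf{39}, 1012--1041.

\bibitem[Chen et~al.(2026)]{CGW2026}
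Chen, Z., Gao, M. and Wang, Q. (2026).
Optimal von Neumann entropy estimation. arXiv:2608.11151.

\bibitem[Fanizza et~al.(2026)]{FOW2026}
Fanizza, M., O'Donnell, R. and Wadhwa, C. (2026).
Spectrum estimation is almost as hard as tomography. arXiv:2607.29680.

\bibitem[Huang et~al.(2020)]{HKP2020}
Huang, H.-Y., Kueng, R. and Preskill, J. (2020).
Predicting many properties of a quantum system from very few measurements.
\emph{Nat. Phys.} \textbf{16}, 1050--1057.

\bibitem[Janson(1997)]{Janson1997}
Janson, S. (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.

\bibitem[Jiao et~al.(2015)]{Jiao2015}
Jiao, J., Venkat, K., Han, Y. and Weissman, T. (2015).
Minimax estimation of functionals of discrete distributions.
\emph{IEEE Trans. Inform. Theory} \textbf{61}, 2835--2885.

\bibitem[Last and Penrose(2017)]{LastPenrose2017}
Last, G. and Penrose, M. (2017).
\emph{Lectures on the Poisson Process}. Cambridge University Press.

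\bibitem[Lepski et~al.(1999)]{Lepski1999}
Lepski, O., Nemirovski, A. and Spokoiny, V. (1999).
On estimation of the \(L_r\) norm of a regression function.
\emph{Probab. Theory Related Fields} \textbf{113}, 221--253.

\bibitem[Liu(2026)]{Liu2026}
Liu, Z. (2026).
Optimal single-copy estimation of quantum state moments. arXiv:2609.37781.

\bibitem[Pelecanos et~al.(2025)]{PTTW2025}
Pelecanos, A., Tan, X., Tang, E. and Wright, J. (2025).
Beating full state tomography for unentangled spectrum estimation.
arXiv:2504.02785.

\bibitem[Senge(2026)]{Senge2026}
Senge, S. (2026).
LAIF: Autoresearch for the rest of us. arXiv:2612.01141, Section~10.30.35.

\bibitem[Song(2026a)]{Song2026a}
Song, X. (2026a).
Local and global risk bounds for quantum entropy estimation under
projective-design measurements. arXiv:2609.29485.

\bibitem[Song(2026b)]{Song2026b}
Song, X. (2026b).
A frame-spread lower bound for quantum entropy estimation under fixed rank-one
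measurements. arXiv:2610.00270.

\bibitem[Stefanski and Cook(1995)]{StefanskiCook1995}
Stefanski, L.~A. and Cook, J.~R. (1995).
Simulation-extrapolation: the measurement error jackknife.
\emph{J. Amer. Statist. Assoc.} \textbf{90}, 1247--1256.

\bibitem[Tropp(2011)]{Tropp2011}
Tropp, J.~A. (2011). Freedman's inequality for matrix martingales.
\emph{Electron. Commun. Probab.} \textbf{16}, 262--270.

\bibitem[Wang(2026)]{Wang2026}
Wang, Q. (2026).
A unified complexity framework for quantum property testing. arXiv:2608.02600.

\bibitem[Webb(2016)]{Webb2016}
Webb, Z. (2016). The Clifford group forms a unitary 3-design.
\emph{Quantum Inf. Comput.} \textbf{16}, 1379--1400.

\bibitem[Wu and Yang(2016)]{WuYang2016}
Wu, Y. and Yang, P. (2016).
Minimax rates of entropy estimation on large alphabets via best polynomial
approximation. \emph{IEEE Trans. Inform. Theory} \textbf{62}, 3702--3720.

\bibitem[Zhu(2017)]{Zhu2017}
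Zhu, H. (2017). Multiqubit Clifford groups are unitary 3-designs.
\emph{Phys. Rev. A} \textbf{96}, 062336.

\end{thebibliography}

\end{document}
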